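\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Neumann heat kernel in a domain and the de Gennes constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal Gaussian upper bound for the Neumann heat kernel in bounded $C^{1,1}$ domains. If the exact factor $\exp(-d^2/4t)$ is kept, the best possible polynomial correction is $(1+d^4/t)^{(1-\Theta_0)/6}$ in every dimension $n\geq2$, where $\Theta_0=0.5901\ldots$ is the de Gennes constant. For convex domains we determine the optimal exponent in every H\"older class and give a necessary and sufficient condition for the kernel to be comparable with the Gaussian one. The condition holds for balls and for all real-analytic convex bodies, but it fails for some $C^\infty$ ones.
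\end{abstract}

\maketitle

\section{Introduction}
Let $D\subset\R^n$, $n\geq2$, be a bounded Lipschitz domain, let $p(t,x,y)$ be the heat kernel of the Neumann Laplacian in $D$, and let $d(x,y)$ be the length of a shortest path from $x$ to $y$ in $\overline D$. For $\xi\geq0$ denote by $\mu(\xi)$ the lowest eigenvalue of $-\frac{d^2}{dr^2}+r^2$ on $(-\xi,\infty)$ with the Neumann condition at $-\xi$. The number
\[
\Theta_0=\min_{\xi\geq0}\mu(\xi)=0.5901\ldots
\]
is known in the theory of superconductivity as the de Gennes constant. Our main result shows that it also governs the off-diagonal size of $p(t,x,y)$.

\begin{theorem}\label{thm:main}
For every bounded $C^{1,1}$ domain $D\subset\R^n$ there is $C=C(D)$ such that
\begin{equation}\label{eq:main}
p(t,x,y)\leq\frac{C}{t^{n/2}}\left(1+\frac{d(x,y)^4}{t}\right)^{(1-\Theta_0)/6}\exp\left(-\frac{d(x,y)^2}{4t}\right)
\end{equation}
for all $x,y\in D$ and $t\leq1$. The bound is optimal: for every $n\geq2$ there are a bounded convex $C^{1,1}$ domain and a sequence $(t_j,x_j,y_j)$ with $d(x_j,y_j)^4/t_j\to\infty$ along which the two sides of \eqref{eq:main} are comparable.
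\end{theorem}

If $D$ is convex, then $d(x,y)=|x-y|$ and $p$ is bounded from below by the Gaussian kernel
\[
k(t,x,y)=(4\pi t)^{-n/2}\exp\left(-|x-y|^2/(4t)\right).
\]
In this case we can tell how large $p/k$ may be for each degree of smoothness of the boundary.

\begin{theorem}\label{thm:holder}
The following statements hold for bounded convex domains in every dimension $n\geq2$.
\begin{itemize}
\item[(a)] Let $\beta=m+\alpha$, where $m\geq1$ is an integer and $0<\alpha\leq1$. If $D$ is $C^{m,\alpha}$, then
\begin{equation}\label{eq:holder}
1\leq\frac{p(t,x,y)}{k(t,x,y)}\leq C\left(1+\frac{|x-y|^{2\beta}}{t}\right)^{(1-\Theta_0)/(4\beta-2)},\qquad x,y\in D,\ t\leq1.
\end{equation}
For some such $D$ the upper bound is attained, up to a constant, along a sequence on which $|x-y|^{2\beta}/t\to\infty$.
\item[(b)] If $D$ is $C^1$ and $\kappa>(1-\Theta_0)/2$, then $p/k\leq C(1+|x-y|^2/t)^\kappa$ for $t\leq1$. For some such $D$ this fails for every $\kappa<(1-\Theta_0)/2$.
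\item[(c)] For some $D$ of class $C^\infty$ the ratio $p/k$ is unbounded on $(0,1]\times D\times D$.
\end{itemize}
\end{theorem}

The next result requires no smoothness. Let $\nu$ be the outer unit normal and $\sigma$ the surface measure on $\partial D$. For convex $D$ we define the non-negative quantities
\begin{align*}
J(s,a)&=\frac1{2s}\int_{\partial D}(z-a)\cdot\nu(z)\,k(s,a,z)\,d\sigma(z),\\
W(t,x,y)&=t\int_0^{1/2}\Big[J\big(ut,x+u(y-x)\big)+J\big(ut,y+u(x-y)\big)\Big]du.
\end{align*}

\begin{theorem}\label{thm:convex}
For every bounded convex domain $D$ there are $c,C>0$ such that
\begin{equation}\label{eq:convex}
c\,e^{cW(t/5,x,y)}\leq\frac{p(t,x,y)}{k(t,x,y)}\leq C\,e^{CW(2t,x,y)},\qquad x,y\in D,\ t\leq1.
\end{equation}
In particular, $p$ and $k$ are comparable for $t\leq1$ if and only if $\limsup_{t\to0}\sup_{x,y}W(t,x,y)<\infty$.
\end{theorem}

Under a mild regularity assumption the criterion involves only the distance $\delta$ to the boundary.

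\begin{corollary}\label{cor:criterion}
Let $D$ be a bounded convex $C^{1,\alpha}$ domain. The global estimates
\begin{equation}\label{eq:global}
\frac{C^{-1}}{(t\wedge1)^{n/2}}\exp\left(-\frac{|x-y|^2}{4t}\right)\leq p(t,x,y)\leq\frac{C}{(t\wedge1)^{n/2}}\exp\left(-\frac{|x-y|^2}{4t}\right)
\end{equation}
hold with some $C$ for all $x,y\in D$ and $t>0$ if and only if
\begin{equation}\label{eq:G}
\sup_{x,y\in D,\ r>0}\ \int_0^{1/2}\mathbf 1\Big\{r\sqrt u\leq\delta\big(x+u(y-x)\big)\leq2r\sqrt u\Big\}\frac{du}{u}<\infty.
\end{equation}
This is the case if $\partial D$ is $C^2$ with positive principal curvatures, for instance for a ball. It is also the case if $\partial D$ is $C^\infty$ and no line has contact of infinite order with it, for instance if $\partial D$ is real-analytic.
\end{corollary}

Gaussian bounds for Neumann heat kernels are classical. Li and Yau \cite{LY} for convex boundaries, and Davies \cite[Theorem 3.2.9]{Da} for extension domains, proved them with $4+\eps$ in place of $4$ in the exponent. Davies and Pang \cite{DP} replaced the $\eps$ by a polynomial factor, which was then improved by Sikora \cite{Si1,Si2} (see also \cite{CS}). In our setting his general theorem reads
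\begin{equation}\label{eq:Sikora}
p(t,x,y)\leq\frac{C}{t^{n/2}}\left(1+\frac{d(x,y)^2}{t}\right)^{(n-1)/2}\exp\left(-\frac{d(x,y)^2}{4t}\right),\qquad t\leq1.
\end{equation}
On manifolds the power $(n-1)/2$ cannot be lowered, as antipodal points of a sphere show \cite{Mo}. For Euclidean domains we know of no uniform improvement of \eqref{eq:Sikora} in the literature, and it seems not to have been known whether any polynomial factor is needed. Theorem \ref{thm:main} shows that one is needed, and that its worst size is $t^{-0.068\ldots}$ instead of $t^{-(n-1)/2}$.

Finer information has been available in special situations. For fixed points outside a strictly convex obstacle, the work of Buslaev \cite{Bu}, Ikeda and Kusuoka \cite{IK} and Hsu \cite{Hs} exhibits an additional factor $\exp(-ct^{-1/3})$. A crude but uniform version of this effect appears in Proposition \ref{prop:bent} below. Precise bounds on the diagonal in convex sets are due to Frank and Larson \cite{FL}. Two-sided bounds with a common exponential constant are used in \cite[Section 7.2]{LL} to study hitting times in convex domains, and Theorem \ref{thm:convex} says when they are available. The inequality $p\geq k$ goes back to the work on domain monotonicity by Chavel \cite{Ch} and Kendall \cite{Ke}. Bass and Burdzy \cite{BB} showed that this monotonicity fails for general pairs of convex domains. Our examples show that a multiplicative constant does not restore it (Remark \ref{rem:monotone}).

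The strategy comes from the work of Ma{\l}ecki and Serafin \cite{MS} on the Dirichlet kernel of a ball, continued in \cite{Se} for convex domains (see \cite{NSS} for other estimates with exact exponents). They split the kernel by the Chapman--Kolmogorov equation, observe that only a $\sqrt t$-neighbourhood of the midpoint matters, and compare each half with a tangent half-space. That comparison rests on domain monotonicity, so for the Neumann problem we carry it out on quadratic forms instead of kernels. We use exponentially weighted $L^2$ norms, as in \cite{Da,Gr}, with a weight that travels along a shortest path. This leads to a harmonic oscillator, as self-similar variables do in \cite{KZ}, and in a half-space its lowest eigenvalue is $n-1+\mu(\xi)$. The extremal situation occurs when the boundary recedes from the path like a suitable multiple of $\sqrt s$, where $s$ is the elapsed time. For killed Brownian motion, power laws caused by square-root barriers were found by Breiman \cite{Br}.

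\section{Preliminaries}
\subsection{Notation}
The letters $c,C$ and the constants implicit in $\lesssim$, $\gtrsim$, $\approx$ and $O(\cdot)$ may depend on $D$ and on parameters fixed in the course of a proof, but never on $t,x,y$. We assume that $t\leq1$ unless stated otherwise. The norm of $L^2(D)$ is $\|\cdot\|$, and points of $\R^n$ are written as $w=(w',w_n)$. By the logarithmic measure on $(0,\infty)$ we mean $ds/s$. We put
\[
\theta=\frac{1-\Theta_0}{4},\qquad\omega(\xi)=\frac{\xi}{1+\xi^3},\quad\xi\geq0.
\]
The function $\omega$ is Lipschitz, it takes comparable values at comparable arguments, and it is integrable with respect to the logarithmic measure.

\begin{lemma}\label{lem:poly}
Let $\Pi(s)=\sum_{i=0}^ma_is^i$. Outside a set of logarithmic measure at most $C(m)$ we have $|\Pi(s)|\approx\max_i|a_i|s^i$. Consequently $\int_0^\infty\omega(|\Pi(s)|/\sqrt s)\,ds/s\leq C(m)$.
\end{lemma}
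\begin{proof}
Remove those $s$ for which the moduli of two non-zero terms have ratio in $[1/(2m),2m]$. For the remaining $s$ the largest modulus is at least twice the sum of the others. The second claim follows because $\omega$ is bounded and $\int_0^\infty\omega(|a_i|s^{i-1/2})\,ds/s\leq2\int_0^\infty\omega(\xi)\,d\xi/\xi$.
\end{proof}

\subsection{The Neumann heat kernel}
The kernel $p$ is the transition density of reflected Brownian motion. It is continuous up to the boundary \cite{BH}, so we allow $x,y\in\overline D$. From \eqref{eq:Sikora} we only need that, for every $\eps>0$,
\begin{equation}\label{eq:rough}
p(t,x,y)\leq C_\eps t^{-n/2}\exp\left(-\frac{d(x,y)^2}{(4+\eps)t}\right),
\end{equation}
and that $p\lesssim1$ for $t\geq1$. For $f\in H^1(D)$ and $0<h\leq1$ we have
\begin{align}
\|f\|^2&\leq h^2\|\nabla f\|^2+Ch^{-n}\|f\|_{L^1(D)}^2,\label{eq:Nash}\\
\|f\|_{L^2(\partial D)}^2&\lesssim h\|\nabla f\|^2+h^{-1}\|f\|^2,\label{eq:trace}\\
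\|f\|^2&\lesssim h^2\|\nabla f\|^2+h^{-1}\int_D\delta f^2.\label{eq:layer}
\end{align}
The first inequality follows from \eqref{eq:rough} and $\|f\|^2-\langle f,e^{h^2\Delta}f\rangle\leq h^2\|\nabla f\|^2$. The other two are obtained by integrating over vertical segments of length comparable to $h$ in boundary charts.

The map $s\mapsto p(s,x,\cdot)$ is smooth from $(0,\infty)$ to $H^1(D)$. For smooth $f(s,z)$, the weak form of the heat equation and Green's formula give
\begin{equation}\label{eq:weak}
\frac{d}{ds}\int_Dp(s,x,z)f\,dz=\int_Dp(s,x,z)(\partial_s+\Delta)f\,dz-\int_{\partial D}p(s,x,z)\,\partial_\nu f\,d\sigma.
\end{equation}
In particular, $H(s)=\int_Dp(s,x,z)k(t-s,z,y)\,dz$ satisfies $H(0+)=k(t,x,y)$ and
\begin{equation}\label{eq:H}
H'(s)=\int_{\partial D}p(s,x,z)\,k(t-s,z,y)\,\frac{(z-y)\cdot\nu(z)}{2(t-s)}\,d\sigma(z).
\end{equation}
If $D$ is convex, the integrand is non-negative. Since $H(t-)=p(t,x,y)$ for $y\in D$, we recover the known bound
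\begin{equation}\label{eq:pk}
p(t,x,y)\geq k(t,x,y),\qquad x,y\in\overline D,\quad D\text{ convex}.
\end{equation}

\subsection{Shortest paths}
We write $d=d(x,y)$ and parametrize a shortest path $\gamma$ from $x$ to $y$ by $[0,t]$, with constant speed $V=d/t$. Suppose that $D$ is $C^{1,1}$. Then $\gamma$ is $C^{1,1}$ and
\begin{equation}\label{eq:geodesic}
\gamma''(s)=\lambda(s)\nu(\gamma(s))\ \text{ a.e.},\qquad0\leq\lambda\lesssim V^2,
\end{equation}
where $\lambda(s)=0$ if $\gamma(s)\in D$; see \cite{Ca}. Moreover, Taylor's formula for the signed distance provides $C_0=C_0(D)$ such that
\begin{equation}\label{eq:taylor}
\nu(a)\cdot(z-a)\leq-\delta(z)+2C_0|z-a|^2,\qquad a\in\partial D,\ z\in D.
\end{equation}
The number $K(\gamma)=t\int_0^t\lambda(s)\,ds$ does not depend on $t$. Since $|\gamma'(0)-(y-x)/t|\leq\int_0^t\lambda$,
\begin{equation}\label{eq:K}
d-|x-y|\leq K(\gamma)\lesssim d^2.
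\end{equation}
We call $\gamma$ \emph{almost straight} if $4C_0K(\gamma)\leq1$. In a convex domain, smooth or not, $\gamma$ is a segment. We then put $\lambda=0$ and regard $\gamma$ as almost straight.

\subsection{Harmonic oscillator}
For an open set $\Omega\subset\R^n$ let $E(\Omega)$ be the infimum of
\[
Q_\Omega(f)=\int_\Omega\big(|\nabla f|^2+|w|^2f^2\big)\,dw
\]
over $f\in H^1(\Omega)$ with $\int_\Omega f^2=1$. Separation of variables gives $E(\R^n)=n$ and $E(\{w_n>-\xi\})=n-1+\mu(\xi)$. We recall from \cite{DH} and \cite[Section 3.2]{FH} that $\mu$ is smooth, $\mu(0)=1$, $\Theta_0\leq\mu\leq1$ on $[0,\infty)$, and $\mu(\xi_0)=\Theta_0$ for $\xi_0=\sqrt{\Theta_0}$.

\begin{lemma}\label{lem:osc}
Let $R\geq n$, $0\leq\eta\leq1/2$ and $\xi\geq0$. The following holds with $C=C(n)$.
\begin{itemize}
\item[(a)] If $B(0,2R)\subset\Omega$, then $E(\Omega)\geq n-CR^{-2}$.
\item[(b)] Suppose that $\Omega$ coincides in $B(0,2R)$ with $\{w_n>-\xi+F(w')\}$, where $F$ is $\eta$-Lipschitz and $F(0)=0$. Then $E(\Omega)\geq n-1+\mu(\xi)-C(\eta+R^{-2})$.
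\end{itemize}
\end{lemma}
\begin{proof}
Take $\chi_1^2+\chi_2^2=1$ with $\chi_1$ supported in $B(0,2R)$, $\chi_2=0$ on $B(0,R)$ and $|\nabla\chi_i|\leq C/R$. Then
\[
Q_\Omega(f)\geq Q_\Omega(\chi_1f)+Q_\Omega(\chi_2f)-CR^{-2}\int_\Omega f^2,\qquad Q_\Omega(\chi_2f)\geq n\int_\Omega(\chi_2f)^2.
\]
In case (a) we have $\chi_1f\in H^1(\R^n)$. In case (b) we transfer $\chi_1f$ to the half-space $\{w_n>-\xi\}$ by the map $w\mapsto(w',w_n-F(w'))$. It preserves the Lebesgue measure and changes both terms of the form by factors $1+O(\eta)$.
\end{proof}

Part (a), applied to a half-space, and the smoothness of $\mu$ at $0$ give
\begin{equation}\label{eq:mu}
0\leq1-\mu(\xi)\lesssim\omega(\xi),\qquad\xi\geq0.
\end{equation}
For $a\in\overline D$ and $0<s\leq1$ we abbreviate $E(s,a)=E\big((D-a)/(2\sqrt s)\big)$. Let $D$ be $C^{1,\alpha}$. For small $s$ we apply Lemma \ref{lem:osc} with $R=ns^{-1/4}$, in coordinates adapted to the tangent half-space at a boundary point nearest to $a$. Either (a) applies, or (b) does with $\eta\lesssim s^{\alpha/4}$. Hence
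\begin{equation}\label{eq:halfspace}
E(s,a)\geq n-1+\mu\left(\frac{\delta(a)}{2\sqrt s}\right)-Cs^{\alpha/4},
\end{equation}
and for the remaining $s$ this is trivial. If $D$ is only $C^1$, the last term is replaced by one that tends to $0$ with $s$, uniformly in $a$.

\section{Upper bounds}
Let $D$ be convex or $C^{1,1}$, and let $\gamma$ be an almost straight shortest path from $x$ to $y$. For $0<s\leq t$ we put $\zeta=z-\gamma(s)$, $L(s)=C_0\int_0^s\lambda$ (so $L=0$ for convex $D$) and
\begin{gather*}
\varphi(s,z)=\frac{\gamma'(s)\cdot\zeta}{2}+\frac{V^2s}{4}+\left(\frac1{8s}-L(s)\right)|\zeta|^2,\\
g(s,z)=p(s,x,z)e^{\varphi(s,z)},\qquad A(s)=s^{n/4}\|g(s,\cdot)\|.
\end{gather*}
A tilde marks the same objects for the reversed path, which starts at $y$. If $V^2s\lesssim1$, then $\varphi\leq|z-x|^2/(6s)+C$, so \eqref{eq:rough} with $\eps=1$ gives
\begin{equation}\label{eq:start}
A(s)\lesssim1\qquad\text{whenever }V^2s\lesssim1.
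\end{equation}

\begin{proposition}\label{prop:energy}
We have
\begin{equation}\label{eq:split}
p(t,x,y)\lesssim A(t/2)\tilde A(t/2)\,t^{-n/2}e^{-d^2/4t}
\end{equation}
and, for almost every $s\in(0,t)$,
\begin{equation}\label{eq:energy}
\frac12\frac{d}{ds}\|g\|^2\leq-\int_D\left(|\nabla g|^2+\frac{|\zeta|^2}{16s^2}\,g^2+\frac{\lambda(s)}2\,\delta\,g^2\right)dz.
\end{equation}
In particular $\|g\|$ is non-increasing and
\begin{equation}\label{eq:logA}
(\log A)'(s)\leq\frac{n-E(s,\gamma(s))}{4s}.
\end{equation}
\end{proposition}
\begin{proof}
Since $\gamma$ is almost straight, $L,\tilde L\leq1/(4t)$. At $s=t/2$ the linear terms of $\varphi$ and $\tilde\varphi$ cancel and the quadratic ones are non-negative. Hence $\varphi+\tilde\varphi\geq d^2/4t$ and
\[
p(t,x,y)=\int_Dp(t/2,x,z)p(t/2,y,z)\,dz\leq e^{-d^2/4t}\int_Dg(t/2,z)\tilde g(t/2,z)\,dz.
\]
Now \eqref{eq:split} follows from the Cauchy--Schwarz inequality.

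Testing the heat equation with $pe^{2\varphi}$ we get
\[
\frac12\frac{d}{ds}\|g\|^2=-\|\nabla g\|^2+\int_D\big(\partial_s\varphi+|\nabla\varphi|^2\big)g^2\,dz.
\]
With $b=1/(8s)-L$ we have $\nabla\varphi=\gamma'/2+2b\zeta$ and
\[
\partial_s\varphi+|\nabla\varphi|^2=\frac{\gamma''\cdot\zeta}{2}+(b'+4b^2)|\zeta|^2=\frac{\gamma''\cdot\zeta}{2}-\left(\frac1{16s^2}+C_0\lambda+\frac Ls-4L^2\right)|\zeta|^2.
\]
Here $4L^2\leq L/s$, while $\gamma''\cdot\zeta/2\leq-\lambda\delta(z)/2+C_0\lambda|\zeta|^2$ by \eqref{eq:geodesic} and \eqref{eq:taylor}. This proves \eqref{eq:energy}. To get \eqref{eq:logA}, drop its last term and substitute $\zeta=2\sqrt s\,w$.
\end{proof}

For a $C^{1,\alpha}$ domain, \eqref{eq:start}, \eqref{eq:logA} and \eqref{eq:halfspace} yield the basic estimate
\begin{equation}\label{eq:Amu}
A(t/2)\lesssim\exp\left(\int_0^{t/2}\frac{1-\mu(\xi(s))}{4s}\,ds\right),\qquad\xi(s)=\frac{\delta(\gamma(s))}{2\sqrt s}.
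\end{equation}

\begin{proposition}\label{prop:straight}
Let $D$ be $C^{m,\alpha}$ and $\beta=m+\alpha$. Assume that $D$ is convex, or that $m=\alpha=1$ and $x,y$ are joined by an almost straight shortest path. Then
\[
p(t,x,y)\lesssim\left(1+\frac{d^{2\beta}}t\right)^{2\theta/(2\beta-1)}t^{-n/2}e^{-d^2/4t}.
\]
\end{proposition}
\begin{proof}
We may assume that $x\neq y$. Take $\rho\in C^{m,\alpha}(\R^n)$ with $\rho\approx\delta$ on $\overline D$. Under either assumption $\rho(\gamma(s))=\Pi(s)+O((Vs)^\beta)$, where $\Pi$ is a polynomial of degree at most $m$. By \eqref{eq:mu},
\[
1-\mu(\xi(s))\lesssim\omega\left(\frac{|\Pi(s)|}{\sqrt s}\right)+\frac{(Vs)^\beta}{\sqrt s}.
\]
Define $s_1$ by $(Vs_1)^\beta=\sqrt{s_1}$, so that $t/s_1=(d^{2\beta}/t)^{1/(2\beta-1)}$. By Lemma \ref{lem:poly}, the range $s\leq s_1$ contributes $O(1)$ to the integral in \eqref{eq:Amu}. For $s>s_1$ we use $1-\mu\leq4\theta$. Thus $A(t/2)\lesssim(1+t/s_1)^\theta$. The same holds for $\tilde A$, and \eqref{eq:split} finishes the proof.
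\end{proof}

Together with \eqref{eq:pk} this gives \eqref{eq:holder}. If $D$ is convex and $C^1$, we integrate \eqref{eq:logA} from $V^{-2}\wedge(t/2)$ and use the $C^1$ version of \eqref{eq:halfspace}. We obtain $A(t/2)\leq C_\eps(1+V^2t)^{\theta+\eps}$ for every $\eps>0$, which is the upper bound in Theorem \ref{thm:holder}(b).

To prove \eqref{eq:main} it remains to treat paths that bend substantially. The last term in \eqref{eq:energy} then produces a gain that exceeds every power of $t$.

\begin{proposition}\label{prop:bent}
Let $D$ be $C^{1,1}$. There is $c>0$ such that $p(t,x,y)\lesssim\exp(-d^2/4t-ct^{-1/3})$ whenever some shortest path from $x$ to $y$ is not almost straight.
\end{proposition}
\begin{proof}
We first consider an almost straight path. Since $\lambda\lesssim t^{-2}$, inequality \eqref{eq:layer} with $h=t^{2/3}$ gives $\lambda t^{2/3}\|g\|^2\lesssim\|\nabla g\|^2+\lambda\int_D\delta g^2$. Hence $(\log\|g\|)'\leq-c\lambda t^{2/3}$ by \eqref{eq:energy}. We integrate this from $s=t^2/2$, where $\|g\|\lesssim t^{-n/2}$ by \eqref{eq:start}, and note that $\int_0^{t^2/2}\lambda\lesssim1$. Doing the same for $\tilde g$ and using \eqref{eq:split} and \eqref{eq:K}, we get
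\begin{equation}\label{eq:damping}
p(t,x,y)\lesssim t^{-n}\exp\left(-\frac{d^2}{4t}-c\,\frac{d-|x-y|}{t^{1/3}}\right).
\end{equation}
By \eqref{eq:K} there is $r_0>0$ such that this applies to all pairs with $d\leq r_0$.

Next, there is $\eta_0>0$ such that $d\geq|x-y|+\eta_0$ for all pairs as in the statement. Otherwise we could find shortest paths $\gamma_j$, parametrized by $[0,1]$, that are not almost straight and converge in $C^1$ to a segment traversed with constant speed. Then $\gamma_j''\to0$ weakly$^*$ in $L^\infty$. Extending $\nu$ continuously to $\overline D$ we get $K(\gamma_j)=\int_0^1\gamma_j''\cdot\nu(\gamma_j)\to0$, a contradiction.

Fix an integer $M$ with $Mr_0^2\geq1+\sup d^2$, the supremum being taken over all pairs. For a chain $x=z_0,z_1,\ldots,z_M=y$ in $\overline D$ put
\[
d_i=d(z_{i-1},z_i),\qquad S=M\sum_{i=1}^Md_i^2,\qquad X=\sum_{i=1}^M\big(d_i-|z_i-z_{i-1}|\big).
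\]
Clearly $S\geq d^2$ and $X\geq0$. If both are equalities, then the polygonal line through the $z_i$ is a shortest path. Being $C^1$, it is a segment, and so $d=|x-y|$. By compactness there is therefore $\eta_1\in(0,1)$ such that every chain with $d\geq|x-y|+\eta_0$ satisfies $S\geq d^2+\eta_1$ or $X\geq\eta_1$. Now write
\[
p(t,x,y)=\int_{D^{M-1}}\prod_{i=1}^Mp(t/M,z_{i-1},z_i)\,dz_1\ldots dz_{M-1}.
\]
If $S\geq d^2+\eta_1$, then \eqref{eq:rough} with a small $\eps$ bounds the integrand by $Ct^{-Mn/2}\exp(-d^2/4t-\eta_1/8t)$. Otherwise $X\geq\eta_1$ and all $d_i\leq r_0$, so \eqref{eq:damping} bounds it by $Ct^{-Mn}\exp(-d^2/4t-c\eta_1t^{-1/3})$. In both cases the power of $t$ is absorbed by decreasing $c$.
\end{proof}

Propositions \ref{prop:straight} and \ref{prop:bent} prove \eqref{eq:main}. We close the section with the upper bound in \eqref{eq:convex}. In view of \eqref{eq:start}, \eqref{eq:split} and \eqref{eq:logA}, it is a consequence of the following lemma.

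\begin{lemma}
If $D$ is convex, then $n-E(s,a)\lesssim sJ(2s,a)$ for $a\in\overline D$ and $s\leq1$.
\end{lemma}
\begin{proof}
Let $\Omega=(D-a)/(2\sqrt s)$ and $E=E(\Omega)$, and let $\psi\geq0$ be the normalized minimizer of $Q_\Omega$. Testing its equation with $e^{-|w|^2/2}$ gives
\[
(n-E)\int_\Omega\psi\,e^{-|w|^2/2}\,dw=\int_{\partial\Omega}\psi\,(w\cdot\nu)\,e^{-|w|^2/2}\,d\sigma.
\]
Since $w\cdot\nu\geq0$, we have $E\leq n$. The potential is non-negative, so $\psi\leq e^Ee^{\Delta}\psi$, where $\Delta$ is the Neumann Laplacian in $\Omega$. After scaling, \eqref{eq:rough} gives $\psi\lesssim1$. Moreover $\int_\Omega|w|^2\psi^2\leq n$, so at least half of the mass of $\psi^2$ lies in $\{|w|^2\leq2n\}$. As $\psi\gtrsim\psi^2$, the integral on the left is bounded from below. Hence $n-E\lesssim\int_{\partial\Omega}(w\cdot\nu)e^{-|w|^2/2}d\sigma\approx sJ(2s,a)$.
\end{proof}

\section{Lower bounds}
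In this section $D$ is convex. We put $v=(y-x)/t$, so that $\gamma(s)=x+sv$, and
\[
q(s,z)=p(s,x,z)\exp\left(\frac{v\cdot\zeta}2+\frac{V^2s}4\right)=g(s,z)\,e^{-|\zeta|^2/8s}.
\]
For $\tau<s$, $\zeta=z-\gamma(s)$ and $\zeta_*=z_*-\gamma(\tau)$, expanding the square gives
\begin{equation}\label{eq:Galilei}
k(s-\tau,z_*,z)\exp\left(\frac{v\cdot(\zeta-\zeta_*)}2+\frac{V^2(s-\tau)}4\right)=k(s-\tau,\zeta_*,\zeta).
\end{equation}
We first show that nothing was lost in \eqref{eq:split}. This is the Neumann counterpart of the midpoint principle of \cite{MS}.

\begin{proposition}\label{prop:midpoint}
For $0<\tau\leq s\leq t$ and $z\in\overline D$ we have
\begin{equation}\label{eq:pointwise}
q(s,z)\gtrsim A(\tau)\,s^{-n/2}e^{-|\zeta|^2/s}.
\end{equation}
Moreover $A(s)\gtrsim A(\tau)\gtrsim1$ and
\begin{equation}\label{eq:factor}
p(t,x,y)\approx A(t/2)\tilde A(t/2)\,k(t,x,y).
\end{equation}
\end{proposition}
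\begin{proof}
For $R\geq2$ let $I(s)$ be the integral of $g(s,\cdot)$ over $D\cap B(\gamma(s),R\sqrt s)$, and let $Q(s)$ be the integral in \eqref{eq:energy}. Take $0\leq\chi\leq1$ equal to $1$ for $|\zeta|\leq R\sqrt s/2$ and to $0$ for $|\zeta|\geq R\sqrt s$, with $|\nabla\chi|\leq s^{-1/2}$. We apply \eqref{eq:Nash} to $\chi g$ with $h=\eta\sqrt s$, and we use the potential term where $\chi\neq1$. This gives
\[
\|g\|^2\leq(2\eta^2+64R^{-2})\,sQ(s)+2\eta^2\|g\|^2+C\eta^{-n}s^{-n/2}I(s)^2.
\]
Fix $\eta$ so small and $R$ so large that $(n/2+1)\|g\|^2\leq2sQ(s)+Cs^{-n/2}I(s)^2$. Then \eqref{eq:energy} implies $(sA^2)'\leq CI^2$. By \eqref{eq:start}, $sA(s)^2\to0$ as $s\to0$, and therefore
\begin{equation}\label{eq:AI}
A(\tau)\lesssim\sup_{\tau'\leq\tau}I(\tau').
\end{equation}
On the other hand, for $\tau'\leq s/2$ the semigroup property, \eqref{eq:pk} and \eqref{eq:Galilei} give
\[
q(s,z)\geq\int_Dq(\tau',z_*)\,k\big(s-\tau',z_*-\gamma(\tau'),\zeta\big)\,dz_*\gtrsim I(\tau')\,s^{-n/2}e^{-|\zeta|^2/s}.
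\]
With \eqref{eq:AI} this proves \eqref{eq:pointwise} for $\tau\leq s/2$. For $s/2<\tau\leq s$ we have $A(\tau)\lesssim A(s/2)$, because $\|g\|$ is non-increasing.

Recall that $g\geq q$ and $|D\cap B(a,\sqrt s)|\gtrsim s^{n/2}$ for $a\in\overline D$. Thus \eqref{eq:pointwise} gives $A(s)\gtrsim A(\tau)$. Likewise $A\gtrsim1$, since $q(s,z)\geq k(s,0,\zeta)$ by \eqref{eq:pk}. Finally,
\[
p(t,x,y)=e^{-|x-y|^2/4t}\int_Dq(t/2,z)\tilde q(t/2,z)\,dz.
\]
Restricting the integral to $B((x+y)/2,\sqrt t)$ and using \eqref{eq:pointwise}, we get the lower bound in \eqref{eq:factor}. The upper one is \eqref{eq:split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Only the lower bound in \eqref{eq:convex} is left. Let $H$ be as in \eqref{eq:H} and let $s\leq t/2$. By \eqref{eq:Galilei},
\[
p(s,x,z)k(t-s,z,y)=e^{-|x-y|^2/4t}\,q(s,z)\,k(t-s,\zeta,0).
\]
The Cauchy--Schwarz inequality gives $\int_Dq\,dz\lesssim A(s)$, so $H(s)\lesssim A(s)k(t,x,y)$. The integrand in \eqref{eq:H} is non-negative and we may insert \eqref{eq:pointwise} there. Using $t-s\geq s$, we obtain
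\[
\frac{H'(s)}{H(s)}\geq c\int_{\partial D}k(s/5,\gamma(s),z)\frac{(z-y)\cdot\nu}{t-s}\,d\sigma\geq-c\int_{\partial D}k(s/5,\gamma(s),z)\,v\cdot\nu\,d\sigma.
\]
The last step holds because $z-y=\zeta-(t-s)v$ and $\zeta\cdot\nu\geq0$.

The function $G(s,a)=\int_Dk(s,a,z)\,dz$ takes values in $[0,1]$. By the divergence theorem, $\partial_sG=-J$ and $\nabla_aG=-\int_{\partial D}k\,\nu\,d\sigma$. Hence
\[
(\log H)'(s)\geq c\left(\frac15J(s/5,\gamma(s))+\frac{d}{ds}G(s/5,\gamma(s))\right).
\]
Integrating over $(0,t/2)$ we find
\[
A(t/2)\gtrsim\frac{H(t/2)}{H(0+)}\geq\exp\left(-c+c\,\frac t5\int_0^{1/2}J\big(ut/5,x+u(y-x)\big)\,du\right).
\]
The same argument applies to $\tilde A$, and \eqref{eq:factor} gives \eqref{eq:convex}. The criterion follows, since $p\approx1\approx k$ when $t\leq1$ is bounded away from $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:criterion}]
For $t\geq1$ we have $p\approx1$ by the semigroup property, so only $t\leq1$ matters. Let $U=U(x,y,r)\subset(0,1/2)$ be the set whose logarithmic measure appears in \eqref{eq:G}.

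Assume \eqref{eq:G}. In \eqref{eq:Amu} we substitute $s=ut$ and split the range into the sets $U(x,y,2^i\sqrt t)$, $i\in\mathbf Z$. By \eqref{eq:mu} the integral is at most $C\sum_i\omega(2^i)<\infty$. Hence $p\approx k$.

Conversely, assume \eqref{eq:global}. By convexity $(z-a)\cdot\nu(z)\geq\delta(a)$ on $\partial D$. Therefore $sJ(s,a)\gtrsim1$ whenever $\sqrt s\leq\delta(a)\leq2\sqrt s$. For $r^2\leq1/5$ this gives $\int_Udu/u\lesssim W(r^2,x,y)$, which is bounded by Theorem \ref{thm:convex}. For $r^2>1/5$ and $u\leq c$ we have $|\delta(x+u(y-x))-\delta(x)|\leq r\sqrt u/2$. Thus $r\sqrt u\approx\delta(x)$ on $U\cap(0,c)$, and \eqref{eq:G} follows.

It remains to check the examples. Condition \eqref{eq:G} holds if, outside a set of bounded logarithmic measure, $\delta(x+u(y-x))\approx\max_{0\leq i\leq m}a_iu^i$ for some $a_i=a_i(x,y)\geq0$ and a fixed $m$. Indeed, each set $\{u:a_iu^{i-1/2}\approx r\}$ has bounded logarithmic measure.

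If the curvatures are positive, let $1-\rho$ be the square of the Minkowski functional of $D$ with respect to an interior point. Then $\rho\approx\delta$ and the Hessian of $-\rho$ is comparable to the identity. Hence $\rho(x+u(y-x))\approx\rho(x)+u(\rho(y)+|x-y|^2)$ for $u\leq1/2$.

In the second case let $\rho\approx\delta$ be a smooth defining function. By compactness there is $m$ such that $\sum_{i=0}^m|\partial_e^i\rho(x)|\gtrsim1$ for all $x\in\overline D$ and unit vectors $e$. So the Taylor polynomial of degree $m$ of $l\mapsto\rho(x+le)$ has a term of modulus at least $cl^m$ for $l\leq1$, while the remainder is $O(l^{m+1})$. Lemma \ref{lem:poly} gives the required form for $l=u|x-y|\leq l_0$, with $l_0$ small and fixed. The range $l_0\leq l\leq\operatorname{diam}D$ has bounded logarithmic measure. Finally, a real-analytic boundary having contact of infinite order with a line would contain the whole line.
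\end{proof}

The last task is to prove that the exponents are optimal. We show that $A$ grows at the maximal rate $s^\theta$ along a suitable arc of a parabola.

\begin{proposition}\label{prop:parabola}
There is $c_0=c_0(D)>0$ with the following property. Let $x=0$ and $y=de_1$ in some orthonormal coordinates, and let $0<\ell<d/8$. Suppose that for every $l\in[\ell,d/8]$ the domain $D$ coincides in $B(le_1,l/2)$ with
\[
\big\{z:\ z_n>-2\xi_0\sqrt{z_1/V}\big\}.
\]
If $(V\ell)^{-1/4}\log(d/\ell)\leq c_0$, then $A(t/2)\gtrsim(d/\ell)^\theta$.
\end{proposition}
\begin{proof}
Put $\eta=(V\ell)^{-1/4}\leq c_0$ and $s_1=\ell/V$, and let $s\in[s_1,t/8]$. We use the variable $w=\zeta/(2\sqrt s)$ and the parameter $\eps=1/(V\sqrt s)\leq\eta^2$. In the ball $|w|\leq2/\eta$ the rescaled domain $\Omega$ is given by
\[
w_n>-\xi_0\sqrt{1+2\eps w_1}.
\]
Lemma \ref{lem:osc}(b) with $R=1/\eta$ gives $E(s,\gamma(s))\geq n-1+\Theta_0-C\eta^2$. As $\eta\log(t/s_1)\leq c_0$, it follows from \eqref{eq:logA} that
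\begin{equation}\label{eq:apriori}
A(s)\lesssim A(s_1)(s/s_1)^\theta.
\end{equation}
On the part of $\partial\Omega$ in this ball we have
\[
w_n=-\xi_0+O(\eta),\qquad\nu=-(1+O(\eps^2))\,e_n-\xi_0\eps\,(1+O(\eta))\,e_1.
\]
Since $2\sqrt s\,\nabla\varphi=\eps^{-1}e_1+w$, the leading terms of the normal derivative cancel:
\begin{equation}\label{eq:cancel}
2\sqrt s\,\partial_\nu\varphi=-\xi_0+\xi_0+O(\eta)=O(\eta).
\end{equation}

Let $\psi_0$ solve $-\psi_0''+r^2\psi_0=\Theta_0\psi_0$ on $\R$ with $\psi_0(-\xi_0)=1$ and $\psi_0'(-\xi_0)=0$. On $(-\xi_0,\infty)$ it is the ground state. Thus on a slightly larger half-line it is positive, and $\psi_0,\psi_0'=O(e^{-r^2/3})$ there. Take a smooth $\chi\geq0$ supported in $B(0,2)$ and equal to $1$ on $B(0,1)$, and put
\[
\psi(w)=\chi(\eta w)\,e^{-|w'|^2/2}\,\psi_0(w_n).
\]
Then $\psi\geq0$ in $\Omega$, and
\begin{equation}\label{eq:quasi}
\big|(-\Delta+|w|^2-n+4\theta)\psi\big|\lesssim\eta e^{-|w|^2/4}\ \text{ in }\Omega,\qquad|\partial_\nu\psi|\lesssim\eta e^{-|w|^2/4}\ \text{ on }\partial\Omega.
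\end{equation}

Let $f(s,z)=\psi(\zeta/(2\sqrt s))$ and $Y(s)=\int_Dgf\,dz$. We have $\partial_sf+2\nabla\varphi\cdot\nabla f=0$, $\Delta\varphi=n/(4s)$ and $\partial_s\varphi+|\nabla\varphi|^2=-|\zeta|^2/(16s^2)$. Therefore \eqref{eq:weak}, applied to $e^\varphi f$, gives
\[
Y'(s)=\frac1{4s}\int_Dg\,\big[(\Delta-|w|^2+n)\psi\big](w)\,dz-\int_{\partial D}g\,(\partial_\nu f+f\partial_\nu\varphi)\,d\sigma.
\]
By \eqref{eq:cancel}, \eqref{eq:quasi}, the Cauchy--Schwarz inequality and \eqref{eq:trace} with $h=\sqrt s$,
\[
\left|Y'(s)-\frac\theta sY(s)\right|\lesssim\eta\,s^{n/4-1}\big(\|g\|+\sqrt s\,\|\nabla g\|\big).
\]
According to \eqref{eq:energy}, $\int_\tau^{2\tau}\|\nabla g\|^2ds\leq\|g(\tau,\cdot)\|^2$. So the integral of the right-hand side over $[\tau,2\tau]$ is $O(\eta A(\tau))$. We sum over $O(\log(d/\ell))$ dyadic intervals and use \eqref{eq:apriori} to get
\[
\left(\frac{t}{8s_1}\right)^{-\theta}Y(t/8)\geq Y(s_1)-C\eta\log(d/\ell)\,A(s_1).
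\]
By \eqref{eq:pointwise} we have $Y(s_1)\gtrsim A(s_1)$. If $c_0$ is small, the right-hand side is therefore at least $cA(s_1)\gtrsim1$. Since $t/s_1=d/\ell$ and $A(t/2)\gtrsim A(t/8)\gtrsim Y(t/8)$, the proof is complete.
\end{proof}

\begin{proof}[Proof of the optimality statements in Theorems \ref{thm:main} and \ref{thm:holder}]
We place infinitely many such arcs on the boundary of one domain. Fix a smooth positive concave function $h_0$ on $[0,\infty)$ that is affine near $0$ and equals $\sqrt u$ for $u\geq1/2$. Fix also a smooth concave function $h_1$ on $(0,1)$ that is symmetric about $1/2$ and equals $\sqrt u$ for $u\leq1/4$. Given $d$, $V$ and $\ell<d/8$, define $h$ on $[0,d]$ by $h(d-l)=h(l)$ and
\[
h(l)=\frac{2\xi_0}{\sqrt V}\times
\begin{cases}
\sqrt\ell\,h_0(l/\ell),&0\leq l\leq d/8,\\
\sqrt d\,h_1(l/d),&d/8\leq l\leq d/2.
\end{cases}
\]
The graph of $-h$ is a smooth convex arc which is straight near its ends. Moreover $h(l)=2\xi_0\sqrt{l/V}$ on $[\ell/2,d/4]$, and
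\begin{equation}\label{eq:hder}
|h^{(i)}|\leq C_i\,V^{-1/2}\ell^{1/2-i},\qquad i\geq1.
\end{equation}
For $j\geq j_0$ we take the arc $\Gamma_j$ with $d_j=2^{-j}$, $V_j=2^{j^2}$ and
\[
\ell_j=V_j^{-1/(2\beta-1)}\ \text{ in case (a)},\qquad\ell_j=j^{12}/V_j\ \text{ in case (b)},\qquad\ell_j=4^{-j}\ \text{ in case (c)}.
\]
Using rigid motions, we join these arcs one after another with matching tangents. The tangent turns by $O((V_j\ell_j)^{-1/2})$ along $\Gamma_j$. So for large $j_0$ we obtain a short convex arc with small total turning. We prolong it at both ends by segments and close it up smoothly to the boundary of a convex domain $D_2\subset\R^2$.

This boundary is smooth except possibly at the point where the arcs accumulate, and $\Gamma_j$ lies at distance comparable to $d_j$ from that point. By \eqref{eq:hder}, the $i$-th derivative of the tangent angle with respect to arc length is $O(V_j^{-1/2}\ell_j^{-1/2-i})$ on $\Gamma_j$. We check the three cases.
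\begin{itemize}
\item[(a)] The last bound equals $O(\ell_j^{\beta-1-i})$. The angle minus its limit, and its derivatives of order $i\leq m-1$, are thus $O(d_j^{\beta-1-i})$ on $\Gamma_j$. By interpolation the derivative of order $m-1$ is $\alpha$-H\"older on $\Gamma_j$, uniformly in $j$. Hence $D_2$ is $C^{m,\alpha}$.
\item[(b)] The turnings are $O(j^{-6})$, so the angle is continuous and $D_2$ is $C^1$.
\item[(c)] All these bounds decay faster than any power of $d_j$, so $D_2$ is $C^\infty$.
\end{itemize}

For $n=2$ we take $D=D_2$. For $n\geq3$ let $N$ be the Minkowski functional of $D_2$ with respect to an interior point. Let $\Phi$ be smooth and convex on $[0,\infty)$, with $\Phi=0$ on $[0,1/2]$ and $\Phi(1)=1$. We put
\[
D=\big\{z:\ \Phi(N(z_1,z_n))+\Phi(|(z_2,\ldots,z_{n-1})|)<1\big\}.
\]
This is a bounded convex domain of the same class as $D_2$, and it is a cylinder over $D_2$ where $|(z_2,\ldots,z_{n-1})|\leq1/2$.

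In the coordinates in which $\Gamma_j$ is the graph $z_n=-h(z_1)$, let $x_j=0$, $y_j=d_je_1$ and $t_j=d_j/V_j$. For large $j$ these points lie in $D$. In all three cases $(V_j\ell_j)^{-1/4}\log(d_j/\ell_j)\to0$. Hence for large $j$ Proposition \ref{prop:parabola} applies at $x_j$ and, by symmetry, at $y_j$. From \eqref{eq:factor} we conclude that
\[
\frac{p(t_j,x_j,y_j)}{k(t_j,x_j,y_j)}\gtrsim\left(\frac{d_j}{\ell_j}\right)^{(1-\Theta_0)/2}.
\]
The ratio $d_j/\ell_j$ tends to infinity. It equals $(d_j^{2\beta}/t_j)^{1/(2\beta-1)}$ in case (a), $(d_j^2/t_j)^{1-o(1)}$ in case (b), and $2^j$ in case (c). This completes the proof of Theorem \ref{thm:holder}. Case (a) with $m=\alpha=1$ completes that of Theorem \ref{thm:main}.
\end{proof}

\begin{remark}\label{rem:monotone}
In the same coordinates the cube $(0,d_j)^n$ is contained in $D$ for large $j$ and has $x_j,y_j$ as vertices. Since $t_j\leq d_j^2$, the method of images shows that its Neumann kernel at $(t_j,x_j,y_j)$ is comparable to $k(t_j,x_j,y_j)$. Hence even for a fixed smooth convex domain $D$ there may be no constant $C$ such that $p_D\leq Cp_{D'}$ on $(0,1]\times D'\times D'$ for all convex $D'\subset D$.
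\end{remark}

\end{document}
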